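# Symmetric fifth and sixth power $L$-functions for $\mathrm{GL}_2$ are entire

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kim and Shahidi proved that the symmetric cube $L$-function of a nonmonomial cusp form on $\mathrm{GL}_2$ over a number field is entire. We prove the same for the symmetric fifth power. We also prove it for the symmetric sixth power when the form is not of solvable polyhedral type. The proof uses Eisenstein series on $E_8$ induced from residual representations of $E_7$.

## 1. Introduction

Let $F$ be a number field with adele ring $\mathbb A$. Let $\pi=\otimes\pi_v$ be a unitary cuspidal representation of $\mathrm{GL}_2(\mathbb A)$, with central character $\omega$ and local Langlands parameters $\phi_v$. For a unitary idele class character $\chi$ put
$$L(s,\pi,\mathrm{Sym}^m\otimes\chi)=\prod_v L(s,\mathrm{Sym}^m\phi_v\otimes\chi_v).$$
All $L$-functions in this paper include every place, unless they carry a superscript $S$.

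### Previous results

* Kim and Shahidi [KS1] proved that this function is entire for $m=3$ when $\pi$ is not monomial. The automorphy of $\mathrm{Sym}^2\pi$ (Gelbart–Jacquet [GJ]), $\mathrm{Sym}^3\pi$ (Kim–Shahidi [KS2]) and $\mathrm{Sym}^4\pi$ (Kim [K]) settles the question of poles for all $m\le4$.
* For $5\le m\le 9$, meromorphic continuation and the functional equation are known [KS3]. For $m=5,6$ and $\mathrm{Sym}^4\pi$ cuspidal, there are no zeros or poles in $\operatorname{Re}s\ge1$ [KS3]. Inside the critical strip these two functions are quotients of entire functions. Poles could therefore be excluded in the zero-free regions of the denominators (see [T] for recent ones). Even the Riemann hypothesis for the denominators would leave possible poles on the critical line.
* For holomorphic modular forms and Hilbert modular forms of regular weight, all symmetric powers are automorphic. This is due to Newton and Thorne [NT], after work of Clozel and Thorne [CT]. These proofs use Galois representations and do not apply to general Maass forms.

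To my knowledge, entireness for general $\pi$ was not known for any $m\ge5$.

### The new result

**Theorem 1.** *Let $F$, $\pi$ and $\chi$ be arbitrary as above.*

(a) *If $\pi$ is not monomial, then $L(s,\pi,\mathrm{Sym}^5\otimes\chi)$ is entire.*

(b) *If $\pi$ is not monomial, tetrahedral or octahedral, then $L(s,\pi,\mathrm{Sym}^6\otimes\chi)$ is entire.*

Local factors have no zeros, so the partial $L$-functions are entire too. The hypothesis in (a) is that of [KS1]. In each case excluded from (b), the sixth symmetric power contains a character, so some twist has a pole. We do not prove that $\mathrm{Sym}^5\pi$ or $\mathrm{Sym}^6\pi$ is automorphic.

**Corollary 2.** *If $\pi$ is not monomial, then the quotient $L(s,\mathrm{Sym}^4\pi\times\pi)/L(s,\mathrm{Sym}^3\pi\otimes\omega)$ and the degree $32$ function $L(s,\pi\times\pi\times\pi\times\pi\times\pi)$ are entire.*

### Method

The known lifts of $\pi$ give a cusp form on a Levi subgroup of corank two in $E_8$. A Rankin–Selberg pole allows us to take a residue of its Eisenstein series in one of the two variables. The $L$-functions in the constant term of the residue then telescope, as they do for Speh representations in [MW2]. For $m=5$, the numerator that remains is, up to twists and a Hecke factor,
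$$L(z,\mathrm{Sym}^5)\,L(z-1,\mathrm{Sym}^1)\,L(z-2,\mathrm{Sym}^3).$$
The Rankin–Selberg function of $\mathrm{Sym}^2\pi\times\mathrm{Sym}^3\pi$ has the same three factors, all evaluated at $z$. Here the two unwanted factors have moved out of the critical strip, so they cannot cancel a pole of the first.

We show that a pole would produce a square-integrable automorphic form. We then follow Kim's observation from [KS1] and find a local component that is not unitary.

## 2. Preliminaries on $\mathrm{GL}_n$

We use the following known results.

**(F1)** For $n\le4$, the representation $\mathrm{Sym}^n\pi$ with local parameters $\mathrm{Sym}^n\phi_v$ at all places is automorphic [GJ, KS2, K, H]. All four are cuspidal unless $\pi$ is monomial or is attached to a tetrahedral or octahedral representation of the Weil group [KS3].

**(F2)** Let $\tau,\tau'$ be unitary cuspidal representations of general linear groups. The function $L(s,\tau\times\tau')$ converges absolutely for $\operatorname{Re}s>1$ and satisfies the standard functional equation. It has no zeros in $\operatorname{Re}s\ge1$ or $\operatorname{Re}s\le0$. It is entire if the ranks differ, and it has a simple pole at $s=1$ if $\tau'=\tilde\tau$ [JS, Sh1, MW2]. By the local Langlands correspondence, its local factors are those of the tensor product of the parameters.

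**Until Section 7 we assume that $\pi$ is not monomial, tetrahedral or octahedral, and we fix $m\in\{5,6\}$.** Let $S$ be a finite set of places, containing the infinite ones, outside which $\pi$, $\chi$ and a fixed additive character are unramified.

If $\pi_v$ is not tempered, it is a complementary series $\operatorname{Ind}(\xi|\cdot|^{r},\xi|\cdot|^{-r})$ with $\xi$ unitary. The representation $\mathrm{Sym}^4\pi_v$ is generic and unitary, so its exponents are less than $1/2$. Hence
$$0<r<1/8. \tag{1}$$

Let $\Gamma=\mathrm{GL}_2(\mathbb C)\times\mathbb C^\times$, and let $c$ be its second coordinate. A representation $V$ of $\Gamma$ has an $L$-function $L(s,V)=\prod_vL(s,V\circ(\phi_v,\chi_v))$. Put
$$A^n=\mathrm{Sym}^n\otimes{\det}^{-n/2}\quad(n\text{ even}),\qquad V_n=\mathrm{Sym}^n\otimes{\det}^{(m-n)/2}\otimes c\quad(n\equiv m \bmod 2).$$
Our function is $L(s,V_m)$. For $n\le4$ we write $A^n(\pi)$ and $V_n(\pi)$ for the corresponding unitary cuspidal representations. The Clebsch–Gordan rule gives
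$$L(s,V_m)=\frac{L(s,A^2\otimes V_{m-2})}{L(s,V_{m-2})\,L(s,V_{m-4})}. \tag{2}$$
So $L(s,V_m)$ is meromorphic, and it is finite and nonzero for $\operatorname{Re}s\ge1$. It also has a functional equation under $(s,\pi,\chi)\mapsto(1-s,\tilde\pi,\chi^{-1})$. Replacing $\chi$ by $\chi|\cdot|^{it}$ translates $s$ by $it$. It therefore suffices to prove the following for every such $\pi$ and every $\chi$.

**Proposition 3.** *The function $L(z,V_m)$ has no pole at a real point $z_0\in[\frac12,1)$.*

We will need one well-behaved place. The next argument is in the spirit of Ramakrishnan [R]. For $v\notin S$, let $g_v$ be the Satake parameter of $\pi_v$ and let $u_v$ be the ratio of its eigenvalues.

**Lemma 4.** *There is $v\notin S$ such that $\pi_v$ is tempered and $u_v^i\ne1$ for $i=1,2,3,4$.*

*Proof.* If $g\in\mathrm{GL}_2(\mathbb C)$ has eigenvalue ratio $u$, put $y=\operatorname{tr}A^2(g)=u+1+u^{-1}$ and $y'=\operatorname{tr}A^4(g)=y^2-y-1$. Define
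$$p(g)=(y+1)\,y\,(y-1)(y-3)=y'^2-yy'-y'-y-2 .$$
Then $p(g)=0$ if $u$ has order at most $4$, and $p(g)\ge0$ if $u$ is real and positive.

At a nontempered place $u_v$ is real and positive. So if the lemma fails, $p(g_v^\ell)\ge0$ for all $v\notin S$ and $\ell\ge1$. For real $s>1$ this gives
$$\frac{L^S(s,A^4\otimes A^4)}{L^S(s,A^2\otimes A^4)L^S(s,A^4)L^S(s,A^2)\zeta_F^S(s)^2}=\exp\sum_{v\notin S}\sum_{\ell\ge1}\frac{p(g_v^\ell)}{\ell\, q_v^{\ell s}}\ \ge\ 1 .$$
By (F2), the left side tends to $0$ as $s\to1^+$. This is a contradiction. ∎

## 3. A cusp form on a Levi subgroup of $E_8$

Let $G$ be the split group of type $E_8$ over $F$. Let $\hat G$ be its dual group, with Lie algebra $\mathfrak g$ and root system $R\subset\mathfrak a=\mathbb R^8$. Roots have squared length $2$ and are identified with coroots. Number the simple roots $\alpha_1,\dots,\alpha_8$ as in Bourbaki.

Let $\theta$ be the highest root. The roots orthogonal to $\theta$ form the system $E_7$ with basis $\alpha_1,\dots,\alpha_7$. Let $\varpi\in\theta^\perp$ be the fundamental weight of this $E_7$ dual to $\alpha_{m-1}$.

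Let $M\subset G$ be the Levi subgroup obtained by omitting $\alpha_{m-1}$ and $\alpha_8$. Its type is $A_1+A_2+A_3$ for $m=5$ and $A_2+A_4$ for $m=6$. Let $\mathfrak g_{k,j}$ be the sum of the root spaces with
$$\langle\alpha,\varpi\rangle=k,\qquad\langle\alpha,\theta\rangle=j .$$
We call $(k,j)\neq(0,0)$ a *relative root* if $\mathfrak g_{k,j}\ne0$. Each such space is a representation of $\hat M$.

The only one with $j=2$ is the line $\mathfrak g_{0,2}$. The others with $j\ge0$ are listed below as representations of the derived group, omitting $(k,0)$ with $k<0$. A bold $\mathbf n$ denotes the standard representation of $\mathrm{SL}_n$ or its dual.

For $m=5$:

| $(1,0)$ | $(2,0)$ | $(3,0)$ | $(4,0)$ | $(\pm3,1)$ | $(\pm2,1)$ | $(\pm1,1)$ | $(0,1)$ |
|---|---|---|---|---|---|---|---|
| $\mathbf2\otimes\mathbf3\otimes\mathbf4$ | $\mathbf3\otimes\wedge^2\mathbf4$ | $\mathbf2\otimes\mathbf4$ | $\mathbf3$ | $\mathbf4$ | $\mathbf2\otimes\mathbf3$ | $\mathbf3\otimes\mathbf4$ | $\mathbf2\otimes\wedge^2\mathbf4$ |

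For $m=6$:

| $(1,0)$ | $(2,0)$ | $(3,0)$ | $(\pm\frac52,1)$ | $(\pm\frac32,1)$ | $(\pm\frac12,1)$ |
|---|---|---|---|---|---|
| $\mathbf3\otimes\wedge^2\mathbf5$ | $\mathbf3\otimes\mathbf5$ | $\mathbf5$ | $\mathbf3$ | $\wedge^2\mathbf5$ | $\mathbf3\otimes\mathbf5$ |

To check the tables, note that the part of $\mathfrak g$ with $j=1$ is the $56$-dimensional representation of $E_7$. Under $\mathrm{SL}_6\times\mathrm{SL}_3\to E_7$ one has
$$\mathfrak e_7=\mathfrak{sl}_6\oplus\mathfrak{sl}_3\oplus(\wedge^2\mathbf6\otimes\mathbf3)\oplus(\wedge^2\mathbf6\otimes\mathbf3)^*,\qquad \mathbf{56}=(\mathbf6\otimes\mathbf3)\oplus(\mathbf6\otimes\mathbf3)^*\oplus\wedge^3\mathbf6 .$$
The element $\varpi$ is conjugate to $\operatorname{diag}(1,1,1,1,-2,-2)\in\mathfrak{sl}_6$ for $m=5$, and to $\frac12\operatorname{diag}(1,1,1,1,1,-5)$ for $m=6$.

Let $\kappa$ be the largest $k$ that occurs with $j=1$. Then
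$$(\kappa,|\varpi|^2)=(3,12)\ \text{ for }m=5,\qquad(\kappa,|\varpi|^2)=(\tfrac52,\tfrac{15}2)\ \text{ for }m=6. \tag{3}$$

The omitted simple roots $\alpha_{m-1}$ and $\alpha_8$ occur in $\mathfrak g_{1,0}$ and $\mathfrak g_{-\kappa,1}$. They are attached to opposite ends of the chain $\alpha_m,\dots,\alpha_7$. Since $\hat G$ is adjoint, $\hat M$ acts faithfully on $\mathfrak g_{1,0}\oplus\mathfrak g_{-\kappa,1}$, and its center acts by arbitrary pairs of scalars.

Write $U_n$ for the standard representation of $\mathrm{GL}_n(\mathbb C)$. The following actions therefore define a surjection $\hat H\to\hat M$.

| $m$ | $H$ | $\mathfrak g_{1,0}$ | $\mathfrak g_{-\kappa,1}$ | $\Pi$ |
|---|---|---|---|---|
| $5$ | $\mathrm{GL}_2\times\mathrm{GL}_3\times\mathrm{GL}_4$ | $U_2\otimes U_3\otimes U_4^*$ | $U_4$ | $V_1(\pi)\otimes A^2(\pi)\otimes V_3(\pi)$ |
| $6$ | $\mathrm{GL}_1\times\mathrm{GL}_3\times\mathrm{GL}_5$ | $U_3^*\otimes\wedge^2U_5$ | $U_1\otimes U_3$ | $V_0(\pi)\otimes A^2(\pi)\otimes A^4(\pi)$ |

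The last column defines a unitary cuspidal representation $\Pi$ of $H(\mathbb A)$.

The kernel of $\hat H\to\hat M$ is $\{(x,x^{-1},1)\}$ for $m=5$ and $\{(x^{-2},x^2,x)\}$ for $m=6$. Dually, $M$ is the subgroup of $H$ defined by $\det h_2=\det h_3$, respectively by $h_1^2=(\det h_3)^2\det h_5$, where $h_n\in\mathrm{GL}_n$. In both cases $H$ is the direct product of $M$ and a central $\mathbb G_m$, namely $\{(x,x,1)\}$, respectively $\{(x^2,1,x)\}$. Hence
$$\sigma=\Pi|_{M(\mathbb A)}$$
is irreducible, unitary, cuspidal and generic.

The three representations of $\Gamma$ that define $\Pi$ give a homomorphism $\Phi:\Gamma\to\hat H\to\hat M$. For $v\notin S$, the Satake parameter of $\sigma_v$ is $t_v=\Phi(g_v,c_v)$, where $c_v$ is the value of $\chi_v$ at a uniformizer.

The center of $\Gamma$ maps to the center of $\hat M$. It acts trivially on $\mathfrak g_{1,0}$, and on $\mathfrak g_{-\kappa,1}$ by the central character of $V_m$. So it acts on $\mathfrak g_{k,j}$ by the $j$-th power of that character. The tables and the Clebsch–Gordan rule now determine each $\mathfrak g_{k,j}$ as a representation of $\Gamma$. For $j=0$ and $k=1,2,\dots$ we obtain, in order,
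$$\begin{aligned}m=5:&\quad (V_3\oplus V_1)\otimes V_3^*,\quad A^2\otimes(A^4\oplus1),\quad A^4\oplus A^2,\quad A^2;\\ m=6:&\quad A^4\otimes(A^4\oplus1),\quad A^2\otimes A^4,\quad A^4 .\end{aligned} \tag{4}$$
For $j=2$ we obtain the character $\eta={\det}^m c^2$. For $j=1$ we obtain
$$\mathfrak g_{k,1}=\bigoplus_{n:\ d_n\ge|k|}V_n, \tag{5}$$
where $n$ runs over $m,m-2,m-4$ and
$$(d_5,d_3,d_1)=(1,3,2),\qquad(d_6,d_4,d_2)=(\tfrac32,\tfrac12,\tfrac52).$$
The proof rests on the fact that the three numbers $d_n$ are distinct.

## 4. Intertwining operators

Put $\Lambda(a,s)=a\varpi+s\theta$. The relative root $(k,j)$ takes the value $ka+js$ on it.

Parabolic subgroups $Q$ with Levi factor $M$ correspond to the chambers cut out by the relative roots in the plane $\mathbb R\varpi\oplus\mathbb R\theta$. Let $\Sigma(Q)$ be the set of relative roots positive on the chamber of $Q$. Let $P$ and $P'$ be the parabolic subgroups with
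$$\Sigma(P)=\{j>0\}\cup\{j=0,\ k>0\},\qquad\Sigma(P')=\{j>0\}\cup\{j=0,\ k<0\},$$
and let $\bar P$ be opposite to $P$.

Let $J_{Q'|Q}(\Lambda)$ be the global standard intertwining operator between the representations induced from $\sigma_\Lambda$ along $Q$ and $Q'$. We work with $K$-finite vectors in the compact picture. Satake parameters are normalized so that $\sigma_{v,\Lambda}$ has parameter $t_vq_v^{-\Lambda}$.

Shahidi [Sh3] attaches local $L$-factors and $\varepsilon$-factors to $\sigma_v$ and $\mathfrak g_{k,j}$. Let $\mathcal L_{k,j}$ and $\varepsilon_{k,j}$ be their products over all places. Then
$$J_{Q'|Q}(\Lambda)=r_{Q'|Q}(\Lambda)\bigotimes_vN_{Q'|Q,v}(\Lambda), \tag{6}$$
where
$$r_{Q'|Q}(\Lambda(a,s))=\prod_{(k,j)\in\Sigma(Q)\setminus\Sigma(Q')}\frac{\mathcal L_{k,j}(ka+js)}{\varepsilon_{k,j}(ka+js)\,\mathcal L_{k,j}(ka+js+1)} .$$
The $N_{Q'|Q,v}$ are the normalized local operators. For $v\notin S$ they preserve the normalized spherical vectors. The $\varepsilon$-factors have no zeros or poles.

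**Lemma 5.** *The functions $\mathcal L_{k,j}(x)$ and $L(x,\mathfrak g_{k,j})$ have the same order at every point with $\operatorname{Re}x>0$. They are equal if $j=1$ and $k<-d_m$.*

*Proof.* The local factors agree at places outside $S$ and at infinite places. If $\pi_v$ is not tempered, then $\sigma_v$ is a principal series, and both factors are by definition the same product of abelian factors.

At the finitely many remaining places $\pi_v$ and $\sigma_v$ are tempered. Both factors are then finite and nonzero for $\operatorname{Re}x>0$. For Shahidi's factors this is the theorem of Heiermann and Opdam [HO, Theorem 1.1]. This proves the first assertion.

For $k<-d_m$, the representation $\mathfrak g_{k,1}$ of $\hat H$ is $U_4$, $U_2\otimes U_3$ or $U_1\otimes U_3$. The Levi subgroup generated by $M$ and this relative root has only factors of type $A$. In that case Shahidi's factors are the Rankin–Selberg factors [Sh2]. These agree with the factors of the parameters by (F1) and (F2). ∎

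The proof of the next lemma uses a device of Y. Zhang [Z].

**Lemma 6.** *Let $v$ be any place. The operator $N_{P'|P,v}(\Lambda(a,s))$ depends only on $a$ and is holomorphic at $a=1$. The operator $N_{\bar P|P,v}(\Lambda(1,s))$ is meromorphic in $s$. For each $s_0$ there is a vector $f_v$ such that $N_{\bar P|P,v}(\Lambda(1,s))f_v$ has a nonzero value or a pole at $s_0$.*

*Proof.* Let $\tau$ be a tempered generic representation of a Levi subgroup $M_0(F_v)$. Its normalized operators $N_{Q'|Q}(\tau,\lambda)$ satisfy $N_{Q''|Q}=N_{Q''|Q'}N_{Q'|Q}$ for all $Q,Q',Q''$ with Levi factor $M_0$. They are unitary for imaginary $\lambda$. See [Sh3, Theorem 7.9], and [A] for infinite places.

In its open right half-plane, a rank-one normalized operator is a convergent integral times a scalar. By [HO] the scalar is finite and nonzero. Factoring into rank-one operators gives two facts.

1. $N_{Q'|Q}(\tau,\lambda)$ is holomorphic wherever $\operatorname{Re}\langle\alpha,\lambda\rangle\ge0$ for all $\alpha\in\Sigma(Q)\setminus\Sigma(Q')$.
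2. $N_{\bar Q|Q}(\tau,\lambda)\ne0$ if $\operatorname{Re}\lambda$ lies in the closed chamber of $Q$.

For the second fact, cross first the walls that contain $\operatorname{Re}\lambda$. These contribute an invertible operator. What remains is a nonzero multiple of a convergent standard intertwining integral, which is nonzero.

If $\pi_v$ is tempered, take $M_0=M$, $\tau=\sigma_v$ and $\lambda_v=0$. Otherwise $\sigma_v$ is induced from $\tau_{\lambda_v}$, where $M_0$ is the maximal torus, $\tau$ is a unitary character and $\lambda_v\in\mathfrak a$. No symmetric power above the eighth occurs in (4). So (1) gives $|\langle\alpha,\lambda_v\rangle|\le 8r<1$ for every root $\alpha$ in a space $\mathfrak g_{k,0}$ with $k>0$.

By induction in stages, our operators are those of $\tau$ at $\lambda=\lambda_v+\Lambda$. We keep the names $P,P',\bar P$ for the corresponding parabolic subgroups with Levi factor $M_0$.

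The operator $N_{P'|P}$ involves only roots with $j=0$ and $k\ge1$. It therefore depends only on $a$, and it is holomorphic at $a=1$ by fact 1. The operator $N_{\bar P|P'}$ involves only roots with $j>0$, which are nonconstant on the line $a=1$. Hence $N_{\bar P|P}=N_{\bar P|P'}N_{P'|P}$ restricts to a meromorphic function on this line.

Now choose $Q$ with Levi factor $M_0$ whose closed chamber contains the real part of $\lambda_0=\lambda_v+\Lambda(1,s_0)$. We have
$$N_{\bar Q|Q}=N_{\bar Q|\bar P}\;N_{\bar P|P}\;N_{P|Q}.$$
The two outer factors involve only roots in $\Sigma(Q)$, so they are holomorphic at $\lambda_0$ by fact 1. If the middle factor, restricted to the line, vanished at $s_0$ on every vector, then so would the left side. This contradicts fact 2. ∎

## 5. A pole produces a square-integrable form

Fix $z_0\in[\frac12,1)$, and put $s_0=z_0+d_m$ and $\Lambda_0=\varpi+s_0\theta$. Thus
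$$\tfrac32\le s_0<2\ \text{ for }m=5,\qquad 2\le s_0<\tfrac52\ \text{ for }m=6. \tag{7}$$
The values $k+s_0$ of the relative roots $(k,1)$ at $\Lambda_0$ lie in $z_0+\mathbb Z$, so they are not integers. In particular, no relative root vanishes at $\Lambda_0$.

**Proposition 7.** *Suppose that $L(z,V_m)$ has a pole at $z_0$. Then for every $v\notin S$, the irreducible spherical representation of $G(F_v)$ with Satake parameter $t_vq_v^{-\Lambda_0}$ is unitary.*

Let $E(f,\Lambda)$ be the Eisenstein series attached to $P$, $\sigma$ and a vector $f$. Let $W(M)=N_G(M)/M$. This group acts freely on the chambers. We use the following parts of Langlands' theory [La]; see [MW1, II.1.7, IV.1, I.4.10, I.4.11].

**(E1)** $E(f,\Lambda)$ is meromorphic. Its cuspidal components vanish except along conjugates of the parabolic subgroups $Q$ with Levi factor $M$. Its constant term along such a $Q$ is the sum, over $w\in W(M)$, of the translates by $w$ of $J_{w^{-1}Q|P}(\Lambda)f$. The exponent of the $w$-th term has real part $w\operatorname{Re}\Lambda$.

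**(E2)** The singularities of $E$, with their orders, are those of these constant terms. Leading terms of iterated Laurent expansions of $E$ are automorphic forms.

**(E3)** An automorphic form on $G$ is square integrable if, for every parabolic subgroup $Q$, each cuspidal exponent $\lambda$ along $Q$ satisfies $\langle\operatorname{Re}\lambda,y\rangle<0$ for all $y\ne0$ in the closed chamber of $Q$.

By Weyl invariance, a term of (E1) that comes from $J_{Q|P}(\Lambda)$ satisfies the condition in (E3) exactly when $\operatorname{Re}\Lambda$ pairs negatively with both edges of the chamber of $Q$.

*Proof of Proposition 7.*

**Step 1: the residue at $a=1$.** By (4) and (F2), $L(x,\mathfrak g_{1,0})$ has a simple pole at $x=1$. It comes from $V_3\otimes V_3^*$ for $m=5$ and from $A^4\otimes A^4$ for $m=6$. All the functions $L(x,\mathfrak g_{k,0})$ are finite and nonzero for $x>1$. By Lemma 5, $r_{P'|P}$ has a simple pole at $a=1$. By Lemma 6, $J_{P'|P}$ has at most a simple pole there. Put
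$$f'=\operatorname{Res}_{a=1}J_{P'|P}f .$$
This vector does not depend on $s$.

Call $Q$ *positive* or *negative* according to the sign of the coordinate $a$ on its chamber. If $Q$ is positive, then $J_{Q|P}$ is a product of rank-one operators for roots with $j>0$. It is therefore regular at the generic point of the line $a=1$. If $Q$ is negative, the same holds for $J_{Q|P'}$, and $J_{Q|P}=J_{Q|P'}J_{P'|P}$.

By (E2), the function
$$\mathcal E(s)=\big[(a-1)E(f,\Lambda(a,s))\big]_{a=1}$$
is meromorphic in $s$. Its constant terms are sums of translates of
$$\mathcal J_Q(s)=J_{Q|P'}(\Lambda(1,s))f',\qquad Q\text{ negative}.$$

**Step 2: $\mathcal E$ has a pole at $s_0$.** Take $f=\otimes f_v$, with $f_v$ the normalized spherical vector for $v\notin S$ and $f_v$ as in Lemma 6 for $v\in S$. By (6),
$$\mathcal J_{\bar P}(s)=\big(\operatorname{Res}_{a=1}r_{P'|P}\big)\cdot r_{\bar P|P'}(\Lambda(1,s))\cdot\bigotimes_vN_{\bar P|P,v}(\Lambda(1,s))f_v .$$
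The first factor is a nonzero constant, and the last does not vanish at $s_0$.

For $k\ge-d_m$ we have $s_0+k\ge z_0>0$. So the two assertions of Lemma 5 together show that the middle factor has the same order at $s_0$ as
$$\frac{L(2s,\eta)}{L(2s+1,\eta)}\prod_k\frac{L(s+k,\mathfrak g_{k,1})}{L(s+k+1,\mathfrak g_{k,1})}=\frac{L(2s,\eta)}{L(2s+1,\eta)}\prod_n\frac{L(s-d_n,V_n)}{L(s+d_n+1,V_n)} .$$
Here we have used (5) and telescoped. The factors involving $\eta$ are finite and nonzero at $s_0$, since $2s_0\ge3$. In the variable $z=s-d_m$, the last product is
$$\frac{L(z,V_5)\,L(z-2,V_3)\,L(z-1,V_1)}{L(z+3,V_5)\,L(z+5,V_3)\,L(z+4,V_1)}\qquad(m=5),$$
$$\frac{L(z,V_6)\,L(z+1,V_4)\,L(z-1,V_2)}{L(z+4,V_6)\,L(z+3,V_4)\,L(z+5,V_2)}\qquad(m=6).$$
At $z=z_0$, every factor other than $L(z,V_m)$ has its argument outside $[0,1]$. These completed $L$-functions are finite and nonzero there, by (F2) and (2). Hence $\mathcal J_{\bar P}$ has a pole at $s_0$.

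The point $\Lambda_0$ lies in an open chamber, so the points $w\Lambda_0$ for $w\in W(M)$ are distinct. The terms of a constant term therefore cannot cancel one another. So $\mathcal E$ has a pole at $s_0$. Let $\psi\ne0$ be its leading Laurent coefficient.

**Step 3: $\psi$ is square integrable.** Only those $\mathcal J_Q$ that have a pole at $s_0$ contribute to the constant terms of $\psi$.

The negative chambers fill a half-plane bounded by the rays through $\theta$ and $-\theta$. They are separated by the rays through $-\varpi+b\theta$, where $b\in\{\kappa,\kappa-1,\dots,-\kappa\}\cup\{0\}$. We go through them in order.

* The first chamber, between $\theta$ and $b=\kappa$, is that of $P'$. Here $\mathcal J_{P'}=f'$ has no pole.
* The second lies between $b=\kappa$ and $b=\kappa-1$. Here $J_{Q|P'}$ is the rank-one operator for the root $(\kappa,1)$. It is of type $\mathrm{GL}_n\times\mathrm{GL}_1\subset\mathrm{GL}_{n+1}$, with $n=4$ or $3$. Its integral converges absolutely when the root has value greater than $(n+1)/2$. That value is $s_0+\kappa\ge\frac92$, so there is no pole.
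* Each edge of any other negative chamber is spanned by $-\theta$, or by $-\varpi+b\theta$ with $b\le\kappa-1$.

For the edges in the last case we have $\langle\Lambda_0,-\theta\rangle=-2s_0<0$ and, by (3) and (7),
$$\langle\Lambda_0,-\varpi+b\theta\rangle=-|\varpi|^2+2bs_0\le\begin{cases}-12+4s_0<0&(m=5),\\[2pt]-\frac{15}2+3s_0<0&(m=6).\end{cases}$$
By (E3), $\psi$ is square integrable.

**Step 4: local unitarity.** Let $v\notin S$. Since $\psi$ is a leading coefficient, it is spherical at $v$ and is a Hecke eigenfunction with Satake parameter $t_vq_v^{-\Lambda_0}$. Its normalized matrix coefficient on $G(F_v)$ is the zonal spherical function with that parameter. This function is therefore positive definite, and the corresponding irreducible representation is unitary. ∎

## 6. Non-unitarity

Let $R'\subset R$ be a root subsystem, with Weyl group $W'$ and a choice of positive roots. Its graded Hecke algebra $\mathbb H(R')=\mathbb C[W']\otimes\operatorname{Sym}(\mathfrak a_{\mathbb C})$ has the relations
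$$x\,s_\alpha-s_\alpha\,s_\alpha(x)=\langle\alpha,x\rangle\qquad(x\in\mathfrak a,\ \alpha\text{ simple}).$$
Unitarity refers to the involution $w^*=w^{-1}$, $x^*=-x+\sum_{\beta>0}\langle\beta,x\rangle s_\beta$. For $\nu\in\mathfrak a$, let $X(R',\nu)$ be the unique irreducible module with central character $W'\nu$ that has a nonzero $W'$-fixed vector. We use two known results.

**(U1)** (Barbasch–Moy [BM]; see also [BC].) Let $t$ be a compact element of the maximal torus of $\hat G$, and put $R_t=\{\alpha\in R:\alpha(t)=1\}$. If the irreducible spherical representation of $G(F_v)$ with parameter $tq_v^{\nu}$ is unitary, then so is $X(R_t,\nu)$.

**(U2)** (The Casimir inequality of Barbasch–Ciubotaru–Trapa [BCT, §2].) On an irreducible unitary module with real central character $\nu$, every eigenvalue of
$$\Omega=\tfrac14\sum_{\alpha,\beta>0}\langle\alpha,\beta\rangle s_\alpha s_\beta$$
is at least $|\nu|^2$.

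**Lemma 8.** *Let $\mu\in\mathfrak a$ and $R_1=R'\cap\mu^\perp$. Let $\rho_1$ be the half-sum of a positive system of $R_1$, and put $\nu=\rho_1+\mu$. Assume that $\langle\alpha,\nu\rangle\notin\{0,\pm1\}$ for all $\alpha\in R'\setminus R_1$. If $X(R',\nu)$ is unitary, then $\nu$ lies in the span of $R'$, and*
$$2|\mu|^2\le\#\{\alpha\in R':\langle\alpha,\mu\rangle>0\}.$$

*Proof.* An element $x\in\mathfrak a$ orthogonal to $R'$ is skew-adjoint, and it acts by the real scalar $\langle x,\nu\rangle$. That scalar must be zero. This proves the first assertion.

Extend the positive system of $R_1$ to $R'$ so that $\mu$ is dominant. Let $W_1$ be the Weyl group of $R_1$, which is the stabilizer of $\mu$ in $W'$. Let $\mathbb C_\nu$ be the $\mathbb H(R_1)$-module on which $W_1$ acts trivially and $\mathfrak a$ acts by $\nu$. Put
$$X=\mathbb H(R')\otimes_{\mathbb H(R_1)}\mathbb C_\nu .$$

We first show that $X$ is irreducible. Its weights are the $w\nu$, with $w$ of minimal length in $wW_1$. They are distinct because $\nu$ is regular. A nonzero submodule contains a vector of some weight $w\nu$. If $w\ne1$, choose a simple root $\alpha$ with $s_\alpha w<w$. Then $s_\alpha w$ is again minimal and $w^{-1}\alpha\notin R_1$, so $\langle\alpha,w\nu\rangle\ne\pm1$.

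The element $T=s_\alpha\alpha-1$ satisfies $xT=Ts_\alpha(x)$ and $T^2=1-\alpha^2$. It therefore sends our vector to a nonzero vector of weight $s_\alpha w\nu$. By induction, the submodule contains the generator of weight $\nu$. So $X$ is irreducible.

As a $W'$-module, $X=\mathbb C[W'/W_1]$. Hence $X=X(R',\nu)$.

We now compute the average eigenvalue of $\Omega$ on $X$. The normalized trace of $\gamma\in W'$ is the proportion of $w\in W'$ with $w\gamma w^{-1}\in W_1$. The terms of $\Omega$ with $\alpha=\beta$ contribute $\frac12|R'^+|$.

Every other nonzero term comes from a pair $\alpha,\beta$ that spans a subsystem $\Psi$ of type $A_2$. Then $s_\alpha s_\beta$ is a rotation of order $3$ in the plane of $\Psi$. Its conjugate by $w$ fixes $\mu$ exactly when $w\Psi\subset R_1$. The sum of $\langle\alpha,\beta\rangle$ over the six ordered pairs of distinct positive roots of $\Psi$ is $2$.

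Let $e$ be the number of subsystems of type $A_2$ in $R_1$. For each $w$, exactly $e$ of the subsystems $\Psi$ satisfy $w\Psi\subset R_1$. Therefore
$$\frac{\operatorname{tr}_X\Omega}{\dim X}=\frac{|R'^+|+e}{2}.$$
The same count within $R_1$ gives
$$|\rho_1|^2=\tfrac14\sum_{\alpha,\beta\in R_1^+}\langle\alpha,\beta\rangle=\frac{|R_1^+|+e}2 .$$
Since $|\nu|^2=|\rho_1|^2+|\mu|^2$, (U2) yields $2|\mu|^2\le|R'^+|-|R_1^+|$. ∎

**Proposition 9.** *Let $v$ be as in Lemma 4. The irreducible spherical representation of $G(F_v)$ with parameter $t_vq_v^{-\Lambda_0}$ is not unitary.*

*Proof.* Write $t=t_v$ and $u=u_v$. The element $t$ is compact because $\pi_v$ is tempered.

Suppose that the representation is unitary. Its contragredient has parameter $t^{-1}q_v^{\Lambda_0}$, and $R_{t^{-1}}=R_t$. By (U1), $X(R_t,\Lambda_0)$ is unitary. We apply Lemma 8 with $R'=R_t$ and $\mu=s_0\theta$.

Let $h\in\mathfrak a$ be the cocharacter $x\mapsto\Phi(\operatorname{diag}(x,x^{-1}),1)$. It comes from a principal $\mathrm{SL}_2$ of $\hat M$. So it is orthogonal to $\varpi$ and $\theta$, and to no root of $\hat M$.

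*The system $R_1=R_t\cap\theta^\perp$.* A root with $j=0$ has even $h$-weight $i$ with $|i|\le8$, and its value at $t$ is $u^{i/2}$. By the choice of $v$, the system $R_1$ consists of the roots orthogonal to both $\theta$ and $h$. None of these has $k=0$, so the condition $k>0$ defines a positive system.

By (4), $\mathfrak g_{1,0}$ is a sum of six irreducible representations of $\Gamma$, each of odd dimension. Thus exactly six roots of $R_1$ have $k=1$, and they are necessarily simple. Both $R_1$ and $\varpi$ lie in the six-dimensional space $\{h,\theta\}^\perp$. So these six roots are all the simple roots, and $\varpi=\rho_1$.

Hence $\Lambda_0=\rho_1+\mu$. Roots with $j=\pm1$ have non-integral values at $\Lambda_0$, and $\langle\theta,\Lambda_0\rangle=2s_0\ge3$. Lemma 8 therefore applies. Let $N$ be the number of roots in $R_t$ with $j>0$. Using (7), we obtain
$$\Lambda_0\in\operatorname{span}R_t,\qquad N\ge4s_0^2\ge\begin{cases}9&(m=5),\\16&(m=6).\end{cases} \tag{8}$$

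*The roots with $j>0$.* By (5), $t$ takes a single value $b_i$ on all roots with $j=1$ and $h$-weight $i$. These values satisfy
$$b_i/b_{i'}=u^{(i-i')/2},\qquad b_ib_{-i}=\theta(t).$$
The number of such roots is $\sum_{n\ge|i|}(2d_n+1)$. For $m=5$ it is $3,10,15$ when $|i|=5,3,1$. For $m=6$ it is $4,6,12,12$ when $|i|=6,4,2,0$.

Let $I=\{i:b_i=1\}$. By the choice of $v$, distinct elements of $I$ differ by at least $10$. The possibilities are as follows. In each bound for $N$ we allow one extra root for $\theta$.

* $I=\emptyset$. Then $N\le1$.
* $I=\{0\}$. Then $m=6$ and $N\le12+1=13$.
* $I=\{i\}$ with $i\ne0$. Then $\theta(t)=b_{-i}\ne1$, so every root of $R_t$ is orthogonal to $h-i\theta$. But $\langle\Lambda_0,h-i\theta\rangle=-2is_0\ne0$.
* $|I|\ge2$ and $m=5$. Then $I=\{5,-5\}$ and $N\le3+3+1=7$.
* $|I|\ge2$ and $m=6$. Then $I$ is $\{6,-6\}$, $\{6,-4\}$ or $\{4,-6\}$, and $N\le4+6+1=11$.

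Each case contradicts (8). ∎

## 7. Conclusion

*Proof of Theorem 1.* Lemma 4 and Propositions 7 and 9 together prove Proposition 3. By the reduction in Section 2, this proves part (b). It also proves part (a) when $\pi$ is neither tetrahedral nor octahedral.

In those two remaining cases take $m=5$, and regard the $V_n$ as representations of the Weil group. The character tables of the binary tetrahedral and octahedral groups give, respectively,
$$V_5=V_1\oplus(V_1\otimes\xi)\oplus(V_1\otimes\xi^2),\qquad V_5=V_3\oplus(V_1\otimes\xi).$$
Here $\xi$ is a cubic character in the first case and a quadratic character in the second. Twists of $V_1$ have entire $L$-functions because $\pi$ is cuspidal. The function $L(s,V_3)$ is entire by [KS1, Theorem 2]. ∎

*Proof of Corollary 2.* Take $m=5$ and $\chi=1$. The quotient in the statement is $L(s,V_5)$. The fifth tensor power of the standard representation is $V_5\oplus V_3^{\oplus4}\oplus V_1^{\oplus5}$. Each summand has an entire $L$-function, by Theorem 1, by [KS1] and by the cuspidality of $\pi$. ∎
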